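\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{example}{\bf Example}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Translation and its converse]{Ramanujan-type formulae for $1/\pi^m$: Translation~and~its~converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The translation method of Guillera and Zudilin derives numerical identities from algebraic transformations of arithmetic power series. We extend it from $1/\pi$ to every power $1/\pi^m$, and we prove a converse. An identity of bounded degree between values of $G$-functions, at any fixed number of algebraic points sufficiently close to the origin, is the specialisation of an algebraic transformation on one of finitely many varieties. The heights of the points need not be related. In particular, a given $G$-function yields Ramanujan-type series for $1/\pi^m$ in only finitely many integer bases.
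\end{abstract}

\maketitle

\begin{flushright}
\begin{minipage}{10cm}\footnotesize
\dots\ translation from one language into another \dots\ is like looking at Flemish tapestries on the wrong side \dots
\begin{center}\textsc{M.~de Cervantes}, \emph{Don Quixote}\end{center}
\end{minipage}
\end{flushright}

\section{Introduction}
\label{s1}

Throughout, $(s)_n=\Gamma(s+n)/\Gamma(s)$ and $\theta=x\,\d/\d x$. Algebraic numbers are regarded as complex numbers, and $h$ is the absolute logarithmic Weil height, so that $h(a/b)=\log\max(|a|,|b|)$ for a reduced fraction.

Ramanujan's list \cite{Ra} of series for $1/\pi$ includes
\begin{align*}
\sum_{n=0}^{\infty}\frac{(\frac12)_n^3}{n!^3}\,(1+6n)\,\frac1{4^n}&=\frac4\pi,\\
\sum_{n=0}^{\infty}\frac{(\frac12)_n(\frac14)_n(\frac34)_n}{n!^3}\,(3+40n)\,\frac1{7^{4n}}&=\frac{49\sqrt3}{9\pi}.
\end{align*}
The classical proofs are modular. Guillera and Zudilin \cite{GZ} showed that such formulae can be read off from the behaviour of a series at a singular point. They start from the limit \cite[Theorem~1]{GZ}
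\begin{equation}
\lim_{x\to1^-}\sqrt{1-x}\sum_{n=0}^\infty\frac{(\frac12)_n\prod_{j=1}^m(s_j)_n(1-s_j)_n}{n!^{2m+1}}\,n^mx^n
=\prod_{j=1}^m\frac{\sin\pi s_j}\pi,
\label{limit}
\end{equation}
where $0<s_j<1$, or from its companion at infinity. An algebraic transformation then `translates' the singular point into a point of convergence; see also \cite{Zu2}.

The limit \eqref{limit} holds for all $m$, but the translations in \cite{GZ} reach only the first power of $1/\pi$. The hypergeometric series for $1/\pi^m$ tabulated by Cohen and Guillera \cite{CG} all have $m\le4$; those with $m=3,4$ were proved by Au \cite{Au}. For larger $m$, the Ramanujan-type formulae known to us come from taking powers of series for $1/\pi$, as in \cite{Zu1}.

This paper has two aims. The first is to perform a translation for every $m$. Theorem~\ref{th1} gives an explicit, geometrically convergent series
\begin{equation}
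\sum_{n=0}^\infty A_nP(n)\,\frac1{M^n}=\frac{\sqrt c}{\pi^m},
\qquad M\in\mathbb Z,\quad P\in\mathbb Q[n],\quad c\in\mathbb Q^\times,
\label{shape}
\end{equation}
with integers $A_n$ and $\deg P=m$. The underlying differential equation has order $2m+1$, and for $m\ge2$ it is not a symmetric power of a second order equation.

The second and main aim is to reverse the method. Guillera and Zudilin suggest that translation may account for all formulae of this kind, which raises the question whether a numerical identity \emph{must} come from a transformation. Theorem~\ref{th2} says that it must, for rapidly convergent series and coefficients of bounded degree. For instance, let $\sum A_nx^n$ and $\sum B_nx^n$ be $G$-functions, and suppose that
$$
\sum_{n=0}^\infty A_nP(n)\,\frac1{M_1^n}=\sum_{n=0}^\infty B_nQ(n)\,\frac1{M_2^n}
$$
with $P,Q\in\mathbb Q[n]$ and integers $M_1,M_2$ beyond a bound that depends only on the two sequences. Then either the common value is algebraic, or the identity is a specialisation of an algebraic transformation whose substitution belongs to a fixed finite list (Theorem~\ref{th3}). It follows that, for given $A_n$ and $m$, only finitely many $M$ occur in \eqref{shape} (Theorem~\ref{th4}). No modular or geometric hypothesis is used.

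For one point, or for points moving along a fixed curve, results of this type belong to the theory of Bombieri \cite{Bo}, the Chudnovskys \cite{CC} and Andr\'e \cite{An}. The closest results we know for several points also tie the points together. David, Hirata-Kohno and Kawashima \cite{DHK} treat hypergeometric values at $\alpha_1/\beta,\dots,\alpha_k/\beta$ with $\beta$ large in terms of the $\alpha_i$. Calegari, Dimitrov and Tang \cite{CDT} treat $\log(1+1/a)$, $\log(1+1/b)$ and their product for $a/b$ very close to~$1$. In Theorem~\ref{th2} the points vary independently. Its formulation is modelled on Beukers' lifting theorem for $E$-functions \cite{Be}.

Section~\ref{s2} contains the series for $1/\pi^m$. In Section~\ref{s3} we state the converse and draw its consequences. Sections~\ref{s4} and~\ref{s5} give its proof, and Section~\ref{s6} records what is left undone.

\section{Translation for every power}
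\label{s2}

Fix $m\ge1$ and put $N=2m+2$ and $M=N(N-1)^{N-1}$. Define integers $A_n$ by
\begin{equation}
\sum_{n=0}^\infty A_nx^n=\frac1{1-Mx}\sum_{j=0}^\infty\frac{(Nj)!}{j!^N}
\biggl(-\frac{x\bigl(1-(N-1)^Nx\bigr)^{N-1}}{(1-Mx)^N}\biggr)^j,
\label{defA}
\end{equation}
and a polynomial of degree $m$ by
$$
P_m(n)=\sum_{j=0}^m\binom{n-\frac12}{m-j}\binom{m-\frac12}{j}(1-N)^j.
$$

\begin{theorem}
\label{th1}
The series \eqref{defA} has radius of convergence greater than $1/M$, and
\begin{equation}
\sum_{n=0}^\infty A_nP_m(n)\,\frac1{M^n}=\frac{N^m(N-1)^{m+1/2}}{m!\,\pi^m}.
\label{allm}
\end{equation}
It satisfies a linear differential equation of order $2m+1$ with maximally unipotent monodromy at $0$ and an ordinary point at $1/M$. The identity component of the differential Galois group is $\mathrm{SO}_{2m+1}$.
\end{theorem}

\begin{proof}
Let $F(z)=\sum_j(Nj)!\,z^j/j!^N$. In the variable $w=N^Nz$ this is the hypergeometric series underlying \eqref{limit} with $s_j=j/N$. As in \cite[Theorem~2]{GZ}, we move the contour to the left in the Barnes integral
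$$
F(z)=\frac1{2\pi i}\int\frac{\Gamma(1+Nt)\,\Gamma(-t)}{\Gamma(1+t)^{N-1}}\,(-z)^t\,\d t .
$$
For large negative $z$ this gives the convergent expansion
\begin{equation}
F=\sum_{j=1}^\infty\frac{(-1)^{j-1}\Gamma(j/N)}{N\,(j-1)!\,\Gamma(1-j/N)^{N-1}}\,\psi^j,
\qquad\psi=(-z)^{-1/N}.
\label{infty}
\end{equation}
The coefficient of $\psi^{m+1}$ is $\gamma=(-1)^m/(N\,m!\,\pi^m)$.

Now let $z$ be the argument in \eqref{defA}, and put $s=Mx/(N(1-Mx))$. The disc $|x|\le1/M$ becomes the half-plane $\Re s\ge-1/(2N)$ together with $\infty$, and
$$
w=-\frac{N^N}{(N-1)^{N-1}}\,s(1+s)^{N-1}.
$$
In this half-plane $w$ vanishes only at $s=0$. We claim that $w\ne1$ there. Since $|1+s|>1-1/N$, a solution of $w=1$ would have $|s|<1/N$. In that disc $\Re(sw'/w)=\Re(1+(N-1)s/(1+s))>0$, so $w$ is starlike and hence univalent. It takes the value $1$ at the boundary point $s=-1/N$, and therefore not inside. This proves the claim.

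Thus $F$ continues holomorphically to the closed half-plane. At $x=1/M$ the function $\psi$ is a local parameter, so $F$ is holomorphic and vanishes there by \eqref{infty}. Hence \eqref{defA} is holomorphic in a neighbourhood of $|x|\le1/M$.

Put $v=1-Mx$ and $\kappa=N^{-m-1}(N-1)^{-m-1/2}$. Then
\begin{align*}
\psi^{-m-1}&=\kappa\,(1-v)^{1/2}\bigl(1+(N-1)v\bigr)^{m+1/2}v^{-m-1},\\
\d(\psi^{-m-1})&=-(m+1)\kappa\,(1-v)^{-1/2}\bigl(1+(N-1)v\bigr)^{m-1/2}v^{-m-2}\,\d v,
\end{align*}
while $F=v\sum_nA_nM^{-n}(1-v)^n$ near $v=0$. Computing the residue of $F\,\d(\psi^{-m-1})$ in both parameters, we obtain
$$
\gamma=\kappa\sum_{n=0}^\infty\frac{A_n}{M^n}\,[v^m]\,(1-v)^{n-1/2}\bigl(1+(N-1)v\bigr)^{m-1/2}
=(-1)^m\kappa\sum_{n=0}^\infty\frac{A_nP_m(n)}{M^n}.
$$
This is \eqref{allm}.

The differential equation is the pull-back of the hypergeometric one, twisted by $1/v$. Its monodromy at $0$ is therefore maximally unipotent. At $v=0$ it has holomorphic solutions with exponents $0,1,\dots,N-2$, so this point is ordinary. The hypergeometric equation has Galois group $\mathrm O_{2m+1}$ by \cite[Theorem~6.5]{BH}, and the pull-back has the same identity component.
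\end{proof}

\begin{example}
For $m=1$ the sequence begins $1,84,7056,592680$, and for $m=2$ it begins $1,18030$. The respective formulae are
$$
\sum_{n=0}^\infty A_n\,\frac{n-2}{108^n}=\frac{12\sqrt3}\pi,
\qquad
\sum_{n=0}^\infty A_n\,\frac{n^2-17n+27}{18750^n}=\frac{900\sqrt5}{\pi^2}.
$$
\qed
\end{example}

\begin{example}
At the price of a polynomial of degree $2m-1$, the limit \eqref{limit} can be translated for all $s_1,\dots,s_m$. Let $F(z)$ now be the series in \eqref{limit} without the factor $n^m$. Near $z=1$ it equals $F_0(z)+(1-z)^{m-1/2}F_1(z)$ with $F_0,F_1$ holomorphic, and the limit in \eqref{limit} is $(-1)^m(\frac12)_mF_1(1)$. Hence $F(4x(1-x))=\sum C_nx^n$ is holomorphic in $|x|<1$. Its coefficient of $(2x-1)^{2m-1}$ at $x=\frac12$ is $-F_1(1)$, that is,
$$
\sum_{n=0}^\infty C_n\binom n{2m-1}\frac1{2^n}=\frac{(-1)^{m-1}}{(\frac12)_m}\prod_{j=1}^m\frac{\sin\pi s_j}\pi .
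$$
\qed
\end{example}

\section{The converse of translation}
\label{s3}

A \emph{$G$-function} is a series $\sum A_nx^n$ over a number field which satisfies a linear differential equation over $\Qb(x)$, and for which the conjugates of $A_n$ and a common denominator of $A_0,\dots,A_n$ grow at most exponentially. The series \eqref{defA} is an example, as are those in \eqref{limit} with rational $s_j$.

Call a column $y$ of $G$-functions a \emph{$G$-vector} if its entries are linearly independent over $\Qb(x)$ and $y'=Ay$ with $A$ over $\Qb(x)$. The constant column $(1)$ is allowed. A \emph{$G$-system} in $x=(x_1,\dots,x_k)$ is a column $Y(x)$ obtained by stacking finitely many Kronecker products $y_1(x_1)\otimes\dots\otimes y_k(x_k)$ of $G$-vectors. Products and derivatives of $G$-functions are $G$-functions. So polynomial identities of bounded degree between their values at $k$ points are linear relations between the values of a suitable $G$-system.

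Fix $d\ge1$ and $\delta>0$. A point $\alpha\in\Qb^k$ is \emph{admissible} if
\begin{equation}
[\mathbb Q(\alpha_i):\mathbb Q]\le d\quad\text{and}\quad0<|\alpha_i|\le e^{-\delta h(\alpha_i)}\qquad(i=1,\dots,k).
\label{adm}
\end{equation}
For a fraction $a/b$ with $0<|a|<b$ this means $|a|\le b^{1-\delta}$. We put $h_*(\alpha)=\min_ih(\alpha_i)$.

A \emph{relation} at $\alpha$ is a row $a$ of algebraic numbers of degree at most $d$ with $aY(\alpha)=0$. There is no restriction on its height. Varieties are irreducible and defined over $\Qb$. If $\alpha$ is a smooth point of a variety $V\subseteq\mathbb A^k$, we say that $a$ \emph{lifts to $V$} if
$$
r(x)Y(x)=0\quad\text{on $V$ near $\alpha$},\qquad r(\alpha)=a,
$$
for a row $r$ of holomorphic functions that are algebraic over $\Qb(V)$. We use freely the fact that such functions restrict to algebraic functions on subvarieties.

\begin{theorem}
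\label{th2}
Let $Y$ be a $G$-system in $k$ variables, and fix $d$ and $\delta$. For every variety $V\subseteq\mathbb A^k$ there are a number $H$ and a dense Zariski open set $V^\circ$ of smooth points, such that every relation at an admissible point $\alpha\in V^\circ$ with $h_*(\alpha)\ge H$ lifts to~$V$.

Consequently, there are a number $H$ and finitely many varieties through the origin, on which no coordinate is constant, such that every relation at an admissible point with $h_*(\alpha)\ge H$ lifts to one of them.
\end{theorem}

The first assertion is proved in Section~\ref{s5}. For the second, apply it to $\mathbb A^k$, then to the components of the complement of $V^\circ$, and so on. Increasing $H$ removes the varieties that miss the origin or have a constant coordinate.

The applications use a separation of variables.

\begin{lemma}
\label{sep}
Let $Y',Y''$ be $G$-systems. Suppose that a relation $a'Y'(\alpha')=a''Y''(\alpha'')$ lifts to a product $V'\times V''$. If $\alpha'\ne0$ is close enough to the origin, in terms of $V'$ and $Y'$, then both sides are algebraic numbers.
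\end{lemma}

\begin{proof}
Take a finite linear projection $p$ of $V'$ onto an affine space. The preimage of the line through $0$ and $p(\alpha')$ is a curve over $\Qb$. Continue one of its branches through $\alpha'$ over a short path from $p(\alpha')$ to $0$. Since $p$ is finite, the branch stays near the origin and ends there.

Restrict the lifted identity to this curve and to $x''=\alpha''$. It becomes $r'Y'(x')=r''Y''(\alpha'')$, and the Puiseux expansions of $r',r'',Y'$ at the origin have algebraic coefficients. Write $Y''(\alpha'')=v_0+\xi_1v_1+\dots+\xi_qv_q$, with algebraic columns $v_j$ and with $1,\xi_1,\dots,\xi_q$ linearly independent over $\Qb$. Comparison of coefficients gives $r''v_j=0$ for $j\ge1$. At $\alpha'$ we conclude that $a''Y''(\alpha'')=a''v_0$.
\end{proof}

\begin{theorem}
\label{th3}
Let $f=\sum A_nx^n$ and $g=\sum B_nx^n$ be non-zero $G$-functions, and fix $d$ and $\delta$. There are a number $H$ and finitely many algebraic Puiseux series $y(x)$ with $y(0)=0$ that have the following property. Suppose that
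\begin{equation}
\sum_{n=0}^\infty A_nP(n)\alpha^n=\sum_{n=0}^\infty B_nQ(n)\beta^n,
\label{two}
\end{equation}
where $(\alpha,\beta)$ is admissible, $h(\alpha),h(\beta)\ge H$, and $P,Q$ are polynomials over a number field of degree at most $d$. Then either the common value is algebraic, or $\beta=y(\alpha)$ for one of these series and \eqref{two} is the case $x=\alpha$ of a transformation
$$
\sum_{n=0}^\infty A_nP(n;x)\,x^n=\sum_{n=0}^\infty B_nQ(n;x)\,y(x)^n.
$$
Here $P(n;x)$ and $Q(n;x)$ are polynomials in $n$ whose coefficients are algebraic functions holomorphic at $\alpha$, with $P(n;\alpha)=P(n)$ and $Q(n;\alpha)=Q(n)$.
\end{theorem}

\begin{proof}
If the minimal equation of $f$ has order $q$, then $\mathbf f=(f,\theta f,\dots,\theta^{q-1}f)^{\mathsf T}$ is a $G$-vector. We have $P(\theta)f=p(x)\mathbf f$ for a row $p$ of rational functions, without poles in a punctured disc that does not depend on $P$. Do the same for $g$. Then \eqref{two} is a relation, with a larger but fixed $d$, for the stack of $\mathbf f(x_1)$ and $\mathbf g(x_2)$.

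By Theorem~\ref{th2} it lifts to the plane or to one of finitely many curves. In the first case Lemma~\ref{sep} applies. In the second, for $H$ large, $(\alpha,\beta)$ lies on a Puiseux branch $x_2=y(x_1)$ of the curve at the origin. If $r_1$ is the part of the lift that multiplies $\mathbf f$, take
$$
P(n;x)=P(n)+\bigl(r_1(x)-p(x)\bigr)(1,n,\dots,n^{q-1})^{\mathsf T},
$$
and define $Q(n;x)$ likewise.
\end{proof}

\begin{theorem}
\label{th4}
Let $Y$ be a $G$-system in $k$ variables, let $\xi$ be a transcendental number, and fix $d$ and $\delta$. Then $h_*(\alpha)$ is bounded on the admissible points for which $\xi=aY(\alpha)$ with a row $a$ of algebraic numbers of degree at most $d$.

In particular, for every $G$-function $\sum A_nx^n$ and every $m\ge1$, a formula \eqref{shape} exists for only finitely many integers $M$, whatever the degree of $P$.
\end{theorem}

\begin{proof}
Suppose that there is a sequence of such points with $h_*\to\infty$. Let $V$ be a minimal Zariski closed set containing infinitely many of them, and keep only those terms. Then $V$ is irreducible and every tail of the sequence is dense in it. So the pairs $(\alpha',\alpha'')$ taken from any tail are dense in $V\times V$. By Theorem~\ref{th2}, applied to the stack of $Y(x')$ and $Y(x'')$, the relation $a'Y(\alpha')=a''Y(\alpha'')$ lifts to $V\times V$ for some pair with $\alpha'$ as small as we please. Lemma~\ref{sep} then makes $\xi$ algebraic, a contradiction.

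For the last assertion take $k=1$, $\alpha=1/M$, $\xi=\pi^{-m}$ and $Y=\mathbf f$ as in the previous proof, with $P/\sqrt c$ in place of $P$.
\end{proof}

\begin{example}
Both conditions in \eqref{adm} matter. For each integer $j\ge1$, the identity $\log(1+\beta)=j\log(1+\alpha)$ holds at $\alpha=1/n$, $\beta=(1+1/n)^j-1$ for all large $n$. These points lie on no finite union of curves, so Theorem~\ref{th3} fails without a fixed $\delta$.

Next, the Chudnovskys' general formula (see \cite[Section~2]{CG}) gives a series for $1/\pi$ with $A_n=(6n)!/((3n)!\,n!^3)$ at $\alpha=1/j(\sqrt{-\ell})$, for each large integer $\ell$. Here $j$ is the modular invariant. The algebraic integer $1/\alpha$ is the largest of its conjugates, so $|\alpha|\le e^{-h(\alpha)}$. Thus there are infinitely many such formulae once the degrees are left unbounded.
\qed
\end{example}

\section{Auxiliary results}
\label{s4}

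The height of a finite family $\xi_1,\dots,\xi_n$ means the height of the projective point $(1:\xi_1:\dots:\xi_n)$. The height of a polynomial is that of its coefficients.

Fix a $G$-system $Y$ of length $\mu$. It satisfies $\partial Y/\partial x_i=A_i(x_i)Y$, with all data defined over a number field $K$. Choose $r_0<1$ so that the series converge in a neighbourhood of the polydisc $|x_i|\le r_0$ and the $A_i$ have no poles in
$$
\mathbb D=\{x:0<|x_i|<r_0\ \text{for all }i\}.
$$
A row $a(x)$ is \emph{horizontal} if $\partial a/\partial x_i=-aA_i$ for all $i$. In that case $a(x)Y(x)$ is constant. Horizontal rows define the \emph{transport} of vectors and subspaces along paths in~$\mathbb D$.

\begin{lemma}
\label{gal}
Let $y$ be one of the $G$-vectors forming $Y$, with $y'=Ay$. For algebraic $\alpha$ with $0<|\alpha|<r_0$, let $U=\sum_jU_j(x-\alpha)^j$ solve $U'=-UA$ with $U_0$ the identity matrix. Then the entries of $U_0,\dots,U_n$ lie in $K(\alpha)$ and have height $O(n(1+h(\alpha)))$, with a constant depending only on $y$.
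\end{lemma}

\begin{proof}
By the Chudnovskys' theorem (\cite{CC}, \cite[Chapter~VIII]{DGS}), a system with a solution made of $G$-functions independent over $\Qb(x)$ satisfies Galochkin's condition. The condition passes to the dual system (\cite[Chapter~IV]{An}, \cite{Na}). It says the following. Let $q$ be a common denominator of $A$ and write $U^{(j)}/j!=UP_j/q^j$. Then the coefficients of the polynomial matrices $P_0,\dots,P_n$ have a common denominator $e^{O(n)}$. The recursion for the $P_j$ shows that their degrees are $O(n)$ and that the conjugates of their coefficients are $e^{O(n)}$. Now put $x=\alpha$.
\end{proof}

The next statement is Faltings' product theorem \cite[Section~3]{Fa}; see \cite[Section~1]{Ev} for explicit constants. The theorem places $\tau$ on a proper product subvariety of controlled degree and height. We retain only one equation of a proper factor, obtained from its Chow form.

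\begin{lemma}
\label{prod}
Given $w_1,\dots,w_l$, $d'$ and $\vartheta>0$, there is a constant $C$ with the following property. Let $\Delta\ne0$ be a polynomial over a number field of degree at most $d'$, in blocks $t^{(j)}$ of $w_j$ variables. Let its degree in $t^{(j)}$ be at most $D_j$, where $D_j\ge CD_{j+1}$ for $j<l$ and $D_l\ge C$. Suppose that its Taylor coefficients at an algebraic point $\tau$ vanish for all exponents $e$ with $\sum_j|e^{(j)}|/D_j<\vartheta$. Then, for some $j$, the point $\tau^{(j)}$ is a zero of a polynomial $\Psi\ne0$ of degree at most $C$, over a field of degree at most $C$, with
$$
D_j\,h(\Psi)\le C\bigl(D_1+\dots+D_l+h(\Delta)\bigr).
$$
\end{lemma}

The case $l=1$ follows from the case $l=2$ on adding a dummy variable with $D_2=1$ and giving it a value of very large height.

From now on $\cM$ denotes the field of meromorphic germs at a point $\tau\in\mathbb C^w$.

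\begin{lemma}
\label{bundle}
Let $x(t)$ be a holomorphic germ at $\tau$ with values in $\mathbb D$. Let $E'\subset\cM$ be a field containing $K(x(t))$ and stable under the partial derivatives. Then the space of rows $r\in E'^\mu$ with $rY(x(t))=0$ has a basis that is holomorphic at $\tau$ and contains an identity submatrix of maximal size. Its fibres are the transports of its fibre at~$\tau$.
\end{lemma}

\begin{proof}
Differentiating $rY=0$ shows that the space is stable under the covariant derivatives. Write its $\cM$-span in a frame of horizontal rows, in reduced echelon form. The derivatives of the basis rows lie in the span and have zero pivot entries, so they vanish. Thus the span has a basis of horizontal rows, and these are holomorphic and independent at $\tau$. Normalise the basis by a maximal submatrix that is invertible at $\tau$. The normalised basis is determined by the span and the chosen columns, so its entries lie in $E'$.
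\end{proof}

Apply this at a smooth point $\beta\in\mathbb D$ of a variety $V$, with $E'$ the field of all germs algebraic over $\Qb(V)$, and call the fibre $\cR_V(\beta)$. It is the largest subspace that annihilates $Y(\beta)$ and whose transport is \emph{algebraic on $V$}, meaning that the ratios of its Pl\"ucker coordinates are. This description survives analytic continuation. Hence $\cR_V$ is invariant under transport along the smooth part of $V\cap\mathbb D$. A relation at $\alpha$ lifts to $V$ exactly when it belongs to $\cR_V(\alpha)$.

The last lemma supplies the surplus of unknowns for Siegel's lemma.

\begin{lemma}
\label{alt}
For every $\varepsilon\in(0,1)$ there is $B=B(\mu,\varepsilon)$ with the following property. Let $E\subset\cM$ be a subfield, and let a row $a\ne0$ and a column $Y$ in $\cM^\mu$ satisfy $aY=0$. Then one of the following holds.
\begin{itemize}
\item[(A)] There is a field $E\subseteq E'\subset\cM$ with $[E':E]\le B$ such that $a$ lies in the $\cM$-span of the rows $r\in E'^\mu$ with $rY=0$.
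\item[(B)] There are $s\ge1$ monomials $b_1,\dots,b_s$ of one degree $L\le B$ in the entries of $a$, linearly independent over $E$, and an integer $c\le\varepsilon s$, such that
\begin{equation}
\rho\,b_\sigma=\sum_{\iota=1}^c\lambda_{\sigma\iota}b_\iota\qquad(\sigma=1,\dots,s).
\label{few}
\end{equation}
Here $\rho\ne0$ and the $\lambda_{\sigma\iota}$ are elements of $\cM$ given by polynomials over $E$, of degree at most $B$, in the entries of $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $L_0$ with $(1-\varepsilon)^{-L_0}>(L_0+1)^\mu$. Let $I\subset E[X_1,\dots,X_\mu]$ be the prime ideal generated by the forms vanishing at $a$. The graded ring
$$
S=(E[X]/I)\otimes_EE(Y)
$$
is reduced, as the characteristic is zero. Evaluation at $a$ maps $S$ to $\cM$ and kills $u=\sum_jY_jX_j$. Let $J\subseteq S$ be the annihilator of $u$.

Suppose first that all forms in $J$ of degree at most $L_0$ vanish at $a$. Since $S$ is reduced, $u^2g=0$ implies $ug=0$. So multiplication by $u$ is injective on $S/J$. The dimensions $s_L=\dim(S/J)_L$ satisfy $s_0=1$ and $s_L\le(L+1)^\mu$. Hence $c=s_L-s_{L-1}\le\varepsilon s_L$ for some $1\le L\le L_0$.

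Take a monomial basis of $(E[X]/I)_L$; its size is $s\ge s_L$. The subspace $uS_{L-1}+J_L$ of $S_L$ has codimension $c$ and vanishes at $a$. Multiplication by $u$ has matrices linear in $Y$, and $J_L$ is the kernel of one of them. By Cramer's rule, the subspace is therefore spanned by vectors whose coordinates are polynomials in $Y$ of degree bounded in terms of $\mu$ and $L_0$. A second use of Cramer's rule gives \eqref{few}, after the monomials are renumbered.

Otherwise there is a form $g$ of degree $L\le L_0$ with $g(a)\ne0$ and $ug\in I_{L+1}\otimes_EE(Y)$. By B\'ezout's theorem, the zero set of $I_{L+1}$ has at most $(L_0+1)^\mu$ irreducible components over $\overline E$. They remain irreducible over $\overline{\cM}$. Let $Z$ be the union of those containing $a$. On each of them $ug$ vanishes and $g$ does not, so $u$ vanishes on $Z$.

The set $Z$ has a bounded number of conjugates over $E$ and is stable under $\operatorname{Gal}(\overline{\cM}/\cM)$. So its field of definition $E'$ lies in $\cM$ and has bounded degree over $E$. The linear span of $Z$ is defined over $E'$, contains $a$ and annihilates $Y$. This is~(A).
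\end{proof}

\section{Proof of the lifting theorem}
\label{s5}

The auxiliary function below is a polynomial in the transported coefficients of the relation, an idea that comes from the graded Pad\'e approximations of \cite{Ch,CC}. Passing to a minimal product of subvarieties of small height is borrowed from Vojta's method as developed by Faltings \cite{Fa}. The determinant in Step~4 is the one familiar from Shidlovskii's lemma.

We prove the first assertion of Theorem~\ref{th2} twice. In \emph{Case~I} we consider only the points with
\begin{equation}
\max_i|\alpha_i|\le\exp\bigl(-\delta\max_ih(\alpha_i)\bigr).
\label{comp}
\end{equation}
\emph{Case~II} is the general one. Steps 1--4 are common to both cases and finish Case~I, for all $V$, $d$ and $\delta$. Step~5 uses Case~I to finish Case~II.

Suppose that the assertion fails for $V$. There are only countably many proper closed subsets of $V$ over $\Qb$. So there is a sequence, indexed by $\nu$, of admissible smooth points $\alpha\in V$ and relations $a\ne0$ that do not lift, such that $h_*(\alpha)\to\infty$ and each proper closed subset contains only finitely many terms.

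Fix a non-principal ultrafilter on the indices. Limits are taken along it, and assertions are meant for \emph{almost all} $\nu$, that is, on a set of the ultrafilter. We suppress $\nu$ from the notation. The word `bounded' and the symbol $O$ refer to constants independent of $\nu$ and of the parameters $D$ and $\eta$ introduced below.

\subsection*{Step 1. Local parameters}
Put $i$ and $i'$ in the same block if $h(\alpha_i)/h(\alpha_{i'})$ has a finite non-zero limit. Let $H_j$ be the least height in the $j$-th block, and order the $l$ blocks so that $H_j/H_{j+1}\to0$. In Case~I there is one block, by Liouville's inequality $|\alpha_i|\ge e^{-dh(\alpha_i)}$.

Sequences of algebraic numbers, identified when they agree for almost all $\nu$, form a field. In Case~II let $\mathbb K_j$ be the subfield of sequences of bounded degree and of height $o(H_j)$. In Case~I let $\mathbb K_1=\Qb$ be the subfield of constant sequences. By Northcott's theorem, it consists of the sequences of bounded degree and bounded height.

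Apply Noether normalisation to the $\mathbb K_j$-algebra generated by the $\alpha_i$ of the $j$-th block. We obtain a tuple $\tau^{(j)}$ of $w_j$ fixed integral linear combinations of these $\alpha_i$, algebraically independent over $\mathbb K_j$, such that the $\alpha_i$ are integral over $\mathbb K_j[\tau^{(j)}]$. Here $w_j\ge1$, because an element algebraic over $\mathbb K_j$ has height $o(H_j)$. The minimal polynomials $\Phi_i(t^{(j)},x_i)$ are monic in $x_i$ and satisfy
$$
\Phi_i(\tau^{(j)},\alpha_i)=0,\qquad\frac{\partial\Phi_i}{\partial x_i}(\tau^{(j)},\alpha_i)\ne0.
$$
Write $j(i)$ for the block of $i$, and put
$$
\omega=\max_i\frac{1+h(\Phi_i)}{H_{j(i)}}.
$$
Then $\omega\to0$, and $\omega=O(1/H_1)$ in Case~I.

For each $\nu$, let $K'\supseteq K$ be a number field containing $\alpha$, $a$ and the coefficients of the $\Phi_i$, of degree at most a fixed $d'$. Put $w=\sum w_j$. The equations $\Phi_i=0$ define a holomorphic germ $x(t)$ at $\tau\in\mathbb C^w$ with $x(\tau)=\alpha$. The field $E=K'(t,x(t))$ has bounded degree over $K'(t)$. In Case~I we have $w=\dim V$, and $x(t)$ parametrises $V$ near $\alpha$.

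Let $a(t)$ be the transport of $a$ to $x(t)$, so that
$$
a(t)Y(x(t))=0.
$$
Give an exponent $e$ the \emph{weight} $\sum_j|e^{(j)}|H_j$. For a holomorphic germ at $\tau$, let $\ord$ be the least weight occurring in its Taylor expansion. We say that a polynomial has \emph{weighted degree} at most $R$ if its degree in each variable of the $j$-th block is at most $R/H_j$, for every $j$.

The equation $\Phi_i=0$ can be rewritten as
$$
x_i-\alpha_i=\sum_{(e,f)\ne(0,0),(0,1)}c_{ef}\,(t^{(j)}-\tau^{(j)})^e(x_i-\alpha_i)^f,
$$
with boundedly many coefficients $c_{ef}\in K'$, of height $O(H_j)$. By iteration, a Taylor coefficient of order $n$ of any power of $x_i(t)-\alpha_i$ is an integer polynomial in the $c_{ef}$, of degree at most $2n$ and length $e^{O(n)}$. This has two consequences.
\begin{itemize}
\item[(i)] For a suitable constant $C_0$, the germ $x(t)$ is holomorphic on the closed polydisc $\Omega$ with centre $\tau$ and radii $e^{-C_0H_j}$, and $|x_i(t)-\alpha_i|\le|\alpha_i|/2$ there. Hence $a(t)$ is holomorphic on $\Omega$.
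\item[(ii)] By Lemma~\ref{gal}, the Taylor coefficients of $a(t)$ of weight at most $R$ lie in $K'$ and have height $O(R)$, once $R$ is large in terms of $\nu$.
\end{itemize}

\subsection*{Step 2. The auxiliary function}
Choose a constant $C_1$ with $\sum_jw_jh(\tau^{(j)})/H_j\le C_1$, and then $T\ge1$ with
\begin{equation}
\delta T/2>d'C_1+1.
\label{T}
\end{equation}
Let $D$ be a parameter, taken very large for each $\nu$. Terms that are independent of $D$, or grow like $\log D$, are then absorbed by $O(\omega D)$. Put $\Lambda=\prod_j(D/H_j)^{w_j}$.

The remainders of $1,x_i,\dots,x_i^n$ on division by $\Phi_i$ have degree $O(n)$ in $t^{(j)}$ and height $O(n(1+h(\Phi_i)))$. So the remainders modulo $\Phi_1,\dots,\Phi_k$ of the polynomials in $(t,x)$ of weighted degree at most $2TD$ involve at most $C_2\Lambda$ monomials, for some constant $C_2\ge1$.

Apply Lemma~\ref{alt} to $E$, $a(t)$ and $Y(x(t))$, with $\varepsilon=1/(2d'C_2)$. \emph{Until the end of Step~4 we suppose that \textup{(B)} holds for almost all $\nu$.} After clearing denominators, $\rho$ and the $\lambda_{\sigma\iota}$ are $K'[t,x]$-linear combinations of monomials of bounded degree in the entries of $Y$. They do not depend on $D$.

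Truncate the power series in $x$ of each such monomial to weighted degree $TD$. This turns $\lambda_{\sigma\iota}$ into a polynomial $\lambda^*_{\sigma\iota}(t,x)$. It has height $O(\omega D)$, because each monomial is a product of boundedly many fixed $G$-functions and $1/H_j\le\omega$.

We look for $p_1,\dots,p_s\in\mathbb Z[t]$, of weighted degree at most $D$, with
\begin{equation}
\sum_{\sigma=1}^sp_\sigma\lambda^*_{\sigma\iota}\equiv0\pmod{\Phi_1,\dots,\Phi_k}\qquad(\iota=1,\dots,c).
\label{siegel}
\end{equation}
These are at most $cC_2\Lambda$ linear equations over $K'$, of height $O(\omega D)$, in at least $s\Lambda\ge2d'cC_2\Lambda$ unknowns. Siegel's lemma \cite[Theorem~2.9.19]{BG} gives a non-zero integer solution of height $O(\omega D)$. The function
$$
\varphi(t)=\sum_{\sigma=1}^sp_\sigma(t)b_\sigma(t)
$$
is non-zero, since the $b_\sigma$ are independent over $E$. By \eqref{few} and \eqref{siegel},
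$$
\rho\varphi=\sum_{\iota=1}^cb_\iota\sum_{\sigma=1}^sp_\sigma\,(\lambda_{\sigma\iota}-\lambda^*_{\sigma\iota}).
$$
On $\Omega$ the coordinates of $t$ have modulus at most $1$, and $|x_i(t)|\le r_0e^{-\delta H_{j(i)}/2}$. Every discarded term of a truncated series contains some $x_i$ to a power exceeding $TD/H_{j(i)}$. Therefore
\begin{equation}
\log\max_\Omega|\rho\varphi|\le-\delta TD/2+O(\omega D).
\label{small}
\end{equation}

\subsection*{Step 3. Vanishing at $\tau$}
We claim that $\ord\varphi>\eta D$ for a sufficiently small constant $\eta>0$. Suppose not. Order the exponents first by weight and then lexicographically. Let $\kappa\in K'$ be the first non-zero Taylor coefficient of $\varphi$, and $\kappa_0$ that of $\rho$.

The first non-zero coefficient of $\rho\varphi$ is $\kappa\kappa_0$. Neither $\kappa_0$ nor its exponent depends on $D$. Cauchy's inequality on $\Omega$ and \eqref{small} give
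$$
\log|\kappa|\le-\delta TD/2+O((\eta+\omega)D).
$$
On the other hand, the Taylor coefficients of the $p_\sigma$ at $\tau$ have height at most $C_1D+O(\omega D)$. Those of the $b_\sigma$ of weight at most $\eta D$ have height $O(\eta D)$, by (ii) and because $L$ is bounded. Liouville's inequality yields
$$
\log|\kappa|\ge-d'h(\kappa)\ge-d'C_1D-O((\eta+\omega)D).
$$
Since $\omega\to0$, the two estimates contradict \eqref{T} for small $\eta$. We fix such an $\eta$.

\subsection*{Step 4. Elimination}
Let $\mathbf b$ be the column of all monomials of degree $L$ in the entries of $a(t)$. Its length $n_0$ is bounded, and $\mathbf b(\tau)\ne0$. It solves a symmetric power of the horizontal system, which is integrable and has coefficients in $E$ holomorphic at $\tau$. Take a fundamental matrix $U$ with first column $\mathbf b$.

Write $\varphi=\mathbf p\mathbf b$, where the row $\mathbf p$ consists of the $p_\sigma$ and zeros. After a constant change of the other columns of $U$ we have
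$$
\mathbf pU=(\varphi_1,\dots,\varphi_q,0,\dots,0),
$$
with $\varphi_1=\varphi$ and $\varphi_1,\dots,\varphi_q$ linearly independent over $\mathbb C$. Some generalised Wronskian matrix $W=(\partial^{e_i}\varphi_j)_{i,j\le q}$, with all $|e_i|<q$, has non-zero determinant.

Define rows $\mathbf p_i$ by $\partial^{e_i}(\mathbf pU)=\mathbf p_iU$. Their entries are $E$-linear combinations of derivatives of the $p_\sigma$ of order less than $n_0$. The matrix with these rows is $W$ times the first $q$ rows of $U^{-1}$. So it has a non-zero maximal minor $\Delta_0\in E$, and $\Delta_0$ is $\det W$ times a holomorphic germ. The first column of $W$ shows that
$$
\ord\Delta_0\ge\eta D-n_0H_l\ge\eta D/2.
$$

The minor $\Delta_0$ is a form of degree $q\le n_0$ in those derivatives. Its coefficients belong to a finite subset of $E$ independent of $D$. Multiply it by a non-zero element of $K'[t]$, also independent of $D$, that makes this subset integral over $K'[t]$. Call the product $\Delta_1$, and let $\Delta\in K'[t]$ be its norm from $E$ to $K'(t)$.

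Then $\Delta\ne0$ has weighted degree $O(D)$ and height $O(\omega D)$. The quotient $\Delta/\Delta_1$ is a polynomial in $\Delta_1$ over $K'[t]$, hence holomorphic at $\tau$. So $\ord\Delta\ge\eta D/2$.

Apply Lemma~\ref{prod} with $D_j=\lceil C_3D/H_j\rceil$ and $\vartheta=\eta/(4C_3)$, for a large constant $C_3$. For some $j$, which we may take independent of $\nu$, we obtain a polynomial $\Psi\ne0$ vanishing at $\tau^{(j)}$. Its degree and the degree of its coefficients are bounded, and $h(\Psi)=O(\omega H_j)$. This is $O(1)$ in Case~I and $o(H_j)$ in Case~II. In both cases $\Psi$ is defined over $\mathbb K_j$, contrary to the algebraic independence of $\tau^{(j)}$.

Hence (A) holds for almost all $\nu$. Express $a(t)$ in the basis given by Lemma~\ref{bundle}. The coefficients are entries of $a(t)$; replace them by their values at $\tau$. We obtain a row $r(t)$, holomorphic at $\tau$ and algebraic of bounded degree over $K'(t)$, with
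\begin{equation}
r(t)Y(x(t))=0,\qquad r(\tau)=a.
\label{lift}
\end{equation}
In Case~I this is a lift of $a$ to $V$, a contradiction. Case~I is proved.

\subsection*{Step 5. Unrelated heights}
In Case~II the germ $x(t)$ need not lie in $V$. We use \eqref{lift} to translate the relation to points covered by Case~I.

Restrict to the line $t=z\tau$, and write $x(z)$ and $r(z)$ for the resulting germs at $z=1$. They are algebraic of bounded degree over $K'(z)$. To see this for $r$, restrict to one hyperplane at a time, first removing common factors from the coefficients of its equations.

We claim that every continuation of $x(z)$ in $|z|\le1$ stays in the polydisc $|x_i|<r_0$ and tends to $0$ with $z$. Let $j=j(i)$, let $n_i$ be the degree of $\Phi_i$ in $x_i$, and consider the circle $|x_i|=e^{-\delta H_j/(2n_i)}$. The non-zero roots of $\Phi_i(0,x_i)$ have modulus at least $e^{-o(H_j)}$. So on this circle
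$$
|\Phi_i(0,x_i)|\ge e^{-\delta H_j/2},\qquad
|\Phi_i(z\tau^{(j)},x_i)-\Phi_i(0,x_i)|\le e^{-\delta H_j+o(H_j)}.
$$
Thus $x_i(z)$ starts inside the circle and cannot reach it. Its limit at $z=0$ is a root of $\Phi_i(0,x_i)$ inside the circle, hence $0$. This proves the claim. In particular, the identity $r(z)Y(x(z))=0$ persists under continuation.

Follow a path from $1$ to $0$ that ends along the positive real axis. The function $x_i(z)$ is non-zero, tends to $0$, and satisfies an equation of bounded degree in $z$ and $x_i$. So there is a constant $C_4$ such that
$$
0<|x_i(1/n)|\le n^{-1/C_4},\qquad h(x_i(1/n))\le C_4\log n
$$
for all integers $n$ that are large in terms of $\nu$. The points $x(1/n)$ satisfy \eqref{comp} with $C_4^{-2}$ in place of $\delta$. They and the rows $r(1/n)$ have degree at most some fixed $d''$. Liouville's inequality gives $h_*(x(1/n))\to\infty$.

The polynomials over $\Qb$ that vanish on the curve $x(z)$ for almost all $\nu$ form a prime ideal. Let $V_1$ be its variety. It contains almost all of the curves, hence almost all of the points $\alpha$, hence $V$. Apply Case~I to $V_1$, $d''$ and $C_4^{-2}$, and let $V_1^\circ$ be the resulting open set. By the definition of $V_1$, for almost all $\nu$ we have $x(z)\in V_1^\circ\cap\mathbb D$ apart from finitely many $z$. Let the interior of our path avoid these values and the singularities of $x(z)$ and $r(z)$.

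By Case~I, the inclusion
\begin{equation}
r(z)\in\cR_{V_1}(x(z))
\label{incl}
\end{equation}
holds at $z=1/n$ for all large $n$. It is expressed by the vanishing of algebraic functions of $z$. These have infinitely many zeros, so \eqref{incl} holds along the whole interior of the path.

Take $z_1$ on the path close to $1$, and transport $\cR_{V_1}(x(z_1))$ to $\alpha$ within a small ball in $\mathbb D$. The resulting subspace $R$ annihilates $Y(\alpha)$, and it contains $a=r(1)$ by \eqref{incl} and continuity. By the identity theorem, its transport is algebraic on the local analytic component of $V_1$ at $\alpha$ that contains $x(z_1)$.

Finally, outside a proper closed subset of $V$, every local analytic component of $V_1$ contains the germ of $V$. Indeed, these components correspond to the points of the normalisation of $V_1$. It suffices to remove from $V$ its singular locus and the images of those components of its preimage in the normalisation that do not dominate $V$. Our points $\alpha$ avoid this subset. So the transport of $R$ is algebraic on $V$, and $a\in R\subseteq\cR_V(\alpha)$. Thus $a$ lifts to $V$. This contradiction completes the proof of Theorem~\ref{th2}.
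\qed

\section{Conclusion}
\label{s6}

Translation produces a Ramanujan-type series for every power of $1/\pi$, and near the origin it is the only source of identities of bounded degree between values of $G$-functions. Both statements fall short of what one would like.

The coefficients in Theorem~\ref{th1} are given by binomial sums. The theorem does not provide a series for $1/\pi^5$ with a single hypergeometric term, and we have not addressed the individual hypergeometric formulae displayed in \cite[Section~5]{GZ}.

In Theorem~\ref{th4} one would like to admit all points of bounded degree in the disc of convergence. Our proof does not reach them, because the parameter $T$ in \eqref{T} must stay bounded. Moreover, the argument is ineffective. It shows that each sequence has finitely many integer bases in \eqref{shape}, but it does not certify that the lists in \cite{CG} are complete.

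\end{document}
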